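\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remarks}{Remarks}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\e}{\varepsilon}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\WW}{\mathcal{W}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Id}{Id}

\begin{document}

\title[Explicit restricted isometries via regularization]
{Explicit restricted isometries beyond the two-thirds barrier via regularization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  Random matrices with $m$ rows act as near isometries on vectors with almost
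  $m$ nonzero coordinates. The best explicit matrices, due to K\"ummerle and
  Mixon, reach sparsity $m^{2/3-o(1)}$, and no argument based on the absolute
  values of the Gram matrix can do better. We show that explicit matrices can
  pass this barrier. We construct in deterministic polynomial time real
  $m\times N$ matrices with $N/m\to\infty$ whose restricted isometry constants
  tend to zero at sparsity $m^{3/4-o(1)}$. The proof passes to coordinates of
  comparable size, which turns a violation of the isometry into a count of
  additive quadruples.
\end{abstract}
\maketitle

\section{Introduction}

A vector $x\in\R^N$ is called $k$-sparse if it has at most $k$ nonzero
coordinates. In compressed sensing one observes $\Phi x$ for an $m\times N$
matrix $\Phi$ with $m<N$, and wants to find $x$. Most guarantees for this task
rest on a condition of Cand\`es and Tao \cite{CT}.

\begin{definition}[Restricted isometry constant]
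  The constant $\delta_k(\Phi)$ is the least $\delta$ such that
  $$
  (1-\delta)\|x\|_2^2\le\|\Phi x\|_2^2\le(1+\delta)\|x\|_2^2
  \qquad\text{for every $k$-sparse $x$}.
  $$
\end{definition}

For example, if $\delta_{2k}<\sqrt2-1$ then $\ell_1$-minimization recovers all
$k$-sparse vectors, and is stable under noise \cite{Can}. A random sign matrix
has small $\delta_k$ for $k$ of order $m/\log(eN/m)$. It is a well known problem,
publicized by Tao \cite{Tao}, to match this with {\em explicit} matrices, that is,
matrices computed in deterministic polynomial time. As in \cite{KM}, we measure
progress by the largest exponent $\alpha$ for which an explicit family satisfies
\begin{equation}\label{goal}
  m\to\infty,\qquad N/m\to\infty,\qquad \delta_k\to0,\qquad k=m^{\alpha-o(1)}.
\end{equation}
Two methods are known to give more than $\alpha=1/2$. We review them, and then
describe a construction that borrows from both.

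\subsection{Cancellation in the Gram matrix}

Unit columns with inner products of order $m^{-1/2}$ are easy to write down,
see e.g.\ \cite{DeV}, and Gershgorin's theorem then gives $\alpha=1/2$.
Bourgain, Dilworth, Ford, Konyagin and Kutzarova \cite{BDFKK} were the first to
go further. Their columns are quadratic chirps, and they used additive
combinatorics to find cancellation in sums of inner products. After the
refinements in \cite{FKS}, this method exceeds $1/2$ by about $10^{-7}$.

\subsection{Absolute values of the Gram matrix}

K\"ummerle and Mixon allowed a few large inner products in exchange for making
the others very small. They controlled the positions of the large ones by an
incidence theorem, and they also found the limit of this method.

\begin{theorem}[The two-thirds barrier \cite{KM}]\label{T:KM}
  There is an explicit family satisfying \eqref{goal} with $\alpha=2/3$.
  Conversely, consider matrices with unit columns, $m\to\infty$ and
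  $N/m\to\infty$. Suppose that $k\le m$ and that the $k\times k$ principal
  submatrices of the entrywise absolute value $|\Phi^*\Phi-\Id|$ have norms
  tending to zero uniformly. Then $k=o(m^{2/3})$.
\end{theorem}

\subsection{The gap between the two methods}

The second method has the better exponent but cannot be improved. The first
method sees cancellation but barely leaves $1/2$. The question answered in this
paper is whether any explicit family has $\alpha>2/3$.

Our starting point is the {\em regularization} step in the greedy algorithm of
Needell and Vershynin \cite{NV}. At a logarithmic cost, they restrict a vector to
a set on which its coordinates agree within a factor of $2$. On such a set a
statement about Euclidean norms becomes a statement about cardinalities, and they
deduce that half of the coordinates chosen in each round are correct. In
\cite{NV} the restricted isometry is a hypothesis, and deterministic matrices are
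mentioned only in passing. We use regularization to establish the isometry.

Here is an outline. Let $q$ be a power of $2$. We take $q$ orthogonal blocks of
dimension $q^3$, each containing several orthonormal bases related by transforms
of Fourier type. A set of slightly fewer than $q^3$ columns is hashed so that
each block receives slightly fewer than $q^2$ of them. If these columns are not
nearly orthonormal, regularization produces a subset of $\F_q^3$ with two
properties: it has many additive quadruples, and it carries a measure with a
sparse spectrum. We show that, for most points, these properties cannot hold in
two different polynomial coordinate systems. Finally we run a bounded number of
hash functions and coordinate systems in parallel. The matrix has $O(q^4)$ rows,
which explains the exponent $3/4$.

\subsection{The construction}

For $j\in\F_q$ define the {\em shear}
$$
\pi_j(u,v_1,v_2)=(u,\ v_1+ju^3,\ v_2+ju^5),\qquad (u,v_1,v_2)\in\F_q^3 .
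$$
The remaining ingredients are specified in Sections~\ref{s: ingredients} and
\ref{s: proof}. The number of each of them does not depend on $q$.

\bigskip
\noindent\textsc{The sheared block matrix}

\nopagebreak\smallskip
\noindent\fbox{\parbox{0.96\textwidth}{
  \textsc{Ingredients:} Unitary $q^3\times q^3$ matrices $U_1,\dots,U_L$;
  lists $\RR_0$ and $\RR$ of invertible $\F_2$-linear maps of $\F_q^4$ and
  $\F_q^3$; a set $J\subset\F_q$.

  \smallskip
  A {\em seed} $\sigma$ consists of a map $R_0\in\RR_0$ and of pairs
  $(j_l,R_l)\in J\times\RR$ for $l=1,\dots,L$. It defines a matrix $\Phi_\sigma$
  with one column for each label $(l,z)\in\{1,\dots,L\}\times\F_q^4$.
  \begin{description}
    \item[Hash] Write $R_0z=(b,a)$ with $b\in\F_q$ and $a\in\F_q^3$.
    \item[Shear] Compute the position $p=R_l\,\pi_{j_l}(a)$.
    \item[Place] Let the column $(l,z)$ of $\Phi_\sigma$ be $e_b\otimes U_l^*e_p$.
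    \item[Stack] Stack the matrices $\Phi_\sigma\otimes\theta_\sigma$ over all
      seeds, where $\theta_\sigma$ are the rows of a normalized sign matrix of
      bounded size. Separate real and imaginary parts.
  \end{description}
}}
\bigskip

\begin{theorem}[Explicit restricted isometries]\label{T:main}
  Let $\e,\delta\in(0,1)$ and let $\kappa$ be a positive integer. For every
  $m\ge m_0(\e,\delta,\kappa)$ there is a real $m\times\kappa m$ matrix $\Phi$
  with unit columns such that
  $$
  \delta_k(\Phi)\le\delta\qquad\text{for all } k\le m^{3/4-\e}.
  $$
  It is computed deterministically in time $C(\e,\delta,\kappa)\,m^{C}$, where
  the exponent $C$ is an absolute constant.
\end{theorem}

\begin{remarks}
  {\bf 1.} Letting the parameters vary slowly gives \eqref{goal} with
  $\alpha=3/4$; see Section~\ref{s: implementation}.

  {\bf 2.} By Theorem~\ref{T:KM}, the proof has to use {\em cancellation}. It
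  enters through exact Fourier identities and through Weil's bound.

  {\bf 3.} The theorem does not solve the full problem of \cite{Tao}, which
  calls for $\alpha=1$. Also, the ratio $N/m$ in our family grows very slowly,
  whereas in \cite{BDFKK} it is a small power of $m$.
\end{remarks}

Section~\ref{s: ingredients} constructs the linear maps and the unitary matrices.
Section~\ref{s: proof} contains the proof of Theorem~\ref{T:main}.
Section~\ref{s: implementation} treats the running time and the limits of the
method.

\section{Mixing maps and spread bases}\label{s: ingredients}

The letters $C,c,C_1,\dots$ stand for positive absolute constants. A quantity is
{\em bounded}, or $O(1)$, if it has a bound that may depend on the fixed
parameters but not on the number of bits $n$. A statement holds for
{\em admissible} $n$ if it holds for all large multiples of an integer that
depends on those parameters. Lists may have repetitions. For functions on
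$\F_2^n$ we write
$$
\widehat w(\zeta)=\sum_a w(a)(-1)^{\zeta\cdot a},\qquad
(w*w')(h)=\sum_a w(a)w'(a+h).
$$
The {\em additive energy} $E(A)$ is the number of quadruples in $A^4$ with sum
zero. Thus $E(A)=\|1_A*1_A\|_2^2=2^{-n}\sum_\zeta\widehat{1_A}(\zeta)^4$.

We collect the published results that we need.

\begin{theorem}[Known results]\label{T:known}\
  \begin{enumerate}
    \item If $K\ge2$ and a nonempty set $X\subset\F_2^n$ has $E(X)\ge|X|^3/K$,
      then some coset of a subspace $V$ with $|V|\le|X|$ contains at least
      $K^{-C}|X|$ points of $X$.
    \item For all large $n$ one can compute in polynomial time linear maps
      $T_1,\dots,T_C$ of $\F_2^n$ such that
      $\dim(V+\sum_iT_iV)\ge(1+c)\dim V$ whenever $\dim V\le n/2$.
    \item If $q$ is a power of $2$ and $P\in\F_q[u]$ has odd degree $d$, then
      $\big|\sum_{u\in\F_q}(-1)^{\Tr P(u)}\big|\le(d-1)\sqrt q$.
    \item Let $A$ be an $s\times d$ matrix of independent uniform signs and let
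      $t\ge0$. With probability at least $1-2e^{-ct^2}$, all unit vectors $x$
      satisfy $\big|\,\|Ax\|_2-\sqrt s\,\big|\le C\sqrt d+t$.
  \end{enumerate}
\end{theorem}

Part 1 is the Balog--Szemer\'edi--Gowers theorem \cite[Section 2.5]{TV} followed
by the polynomial Freiman--Ruzsa theorem \cite{GGMT}. Part 2 is the construction
of dimension expanders in \cite{BY}, which uses a reduction from \cite{DS}.
Part 3 is Weil's bound \cite[Theorem 5.38]{LN}, and Part 4 is
\cite[Theorem 5.39]{Ver}.

\subsection{Mixing maps}

\begin{definition}[Mixing list]
  A list $\RR$ of invertible linear maps of $\F_2^n$ is
  {\em $(\gamma,\eta)$-mixing} if the following holds for every nonempty set $A$
  and every subspace $H$. For all but an $\eta$ fraction of the maps $R\in\RR$,
  the set $RA$ meets at least $2^{-\gamma n}\min(|A|,2^n/|H|)$ cosets of $H$.
\end{definition}

\begin{proposition}[Mixing lists of constant length]\label{P:mix}
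  Let $\gamma,\eta\in(0,1)$. For admissible $n$ there is a
  $(\gamma,\eta)$-mixing list whose length does not depend on $n$. Moreover,
  with $H_0=\{0\}\times\F_2^{n/2}$, the size of $R^{-1}H_0\cap R'^{-1}H_0$ is
  bounded for any two different members $R,R'$ of the list.
\end{proposition}

The proof follows the pattern of the constant-seed condensers in
\cite{BKSSW,Raz}: one finds a short list with one good member, and then merges
the list. We need all maps to be linear. The use of dimension expanders and the
Freiman--Ruzsa theorem for this purpose is due to Li and Zhong \cite{LZ}.
Merging along a curve is due to Dvir and Wigderson \cite{DW}, and we use its
analysis in \cite{DKSS}.

\begin{lemma}[Halving]\label{L:half}
  Let $(T_i)$ consist of the identity of $\F_2^r$, the maps in Part~2 of
  Theorem~\ref{T:known}, and their transposes. For $\gamma\in(0,1/2)$ there is
  $c_\gamma>0$ such that the following holds for large $r$ and all
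  $\alpha\in[\gamma,1-\gamma]$. If the images of
  $A\subset\F_2^r\times\F_2^r$ under the maps
  $$
  (x,y)\mapsto x,\qquad (x,y)\mapsto y,\qquad (x,y)\mapsto x+T_iy
  $$
  all have size at most $2^{\alpha r}$, then $|A|\le2^{2(\alpha-c_\gamma)r}$.
\end{lemma}

\begin{proof}
Put $s=2^{\alpha r}$ and $K=2^{2c_\gamma r}$, and suppose that $|A|>s^2/K$.
Delete the pairs whose first coordinate has fewer than $s/2K$ partners. At least
$s^2/2K$ pairs remain. Let $X$ and $Y$ be their projections, so that
$s/2K\le|X|\le s$. By the Cauchy--Schwarz inequality, the equation $x+y=x'+y'$
has at least $s^3/4K^2$ solutions with $x,x'\in X$ and $y,y'\in Y$. It has at
most $(E(X)E(Y))^{1/2}$ solutions, and $E(Y)\le s^3$. Hence
$E(X)\ge s^3/16K^4$.

Part~1 of Theorem~\ref{T:known} now gives a coset $x_0+V$ with $|V|\le s$ such
that at least $2s^2K^{-C_1}$ pairs have $x\in x_0+V$. The set $Y'$ of those $y$
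with at least $sK^{-C_1}$ partners in this coset satisfies $|Y'|\ge sK^{-C_1}$.
For $y\in Y'$, the image of $A$ under $x+T_iy$ has at least $sK^{-C_1}$ points
in $x_0+T_iy+V$. So $T_iY'$ meets at most $K^{C_1}$ cosets of $V$. It follows
that $Y'$ meets at most $K^{C_2}$ cosets of $V'=\bigcap_iT_i^{-1}V$. Therefore
$$
(\alpha-C_3c_\gamma)r\le\dim V'\le\dim V\le\alpha r .
$$
For all $i$ we have $T_iV'\subset V$. Since the list is closed under
transposition, also $T_iV^\perp\subset V'^\perp$. One of the spaces $V'$ and
$V^\perp$ has dimension at most $r/2$, and both have dimension at least
$(\gamma-C_3c_\gamma)r$. Part~2 of Theorem~\ref{T:known} yields
$C_3c_\gamma\ge c(\gamma-C_3c_\gamma)$, which fails for small $c_\gamma$.
\end{proof}

\begin{lemma}[One good map]\label{L:somewhere}
  Let $\gamma\in(0,1/2)$. For admissible $n$ there are linear maps
  $S_1,\dots,S_h$ of $\F_2^n$, with $h$ independent of $n$, such that every
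  nonempty set $A$ and every subspace $H$ satisfy
  $$
  \max_i|S_iA+H|\ge2^{-8\gamma n}\min(2^n,|A||H|).
  $$
\end{lemma}

\begin{proof}
Choose $t\ge1/c_\gamma$ with $2^{-t}\le\gamma$, and put $r=n/2^t$. Let $\LL$ be
the list of all maps $\F_2^n\to\F_2^r$ obtained by composing $t$ halving maps.
Suppose all images of $A$ under $\LL$ have size at most $2^{(1-\gamma)r}$. Going
back through the $t$ steps, Lemma~\ref{L:half} lowers the exponent $\alpha$ by
$c_\gamma$ each time until it reaches $\gamma$. Thus
\begin{equation}\label{short}
  |A|>2^{\gamma n}\quad\text{implies}\quad
  |\Lambda A|>2^{(1-\gamma)r}\ \text{ for some }\Lambda\in\LL .
\end{equation}

Regard a tuple in $\LL^p$ as a map to $\F_2^{pr}$. We claim that if
$|A|\ge2^{pr+\gamma n}$, then $|\Lambda A|\ge|\LL|^{-p}2^{(1-\gamma)pr}$ for some
$\Lambda\in\LL^p$. For $p=0$ this holds for every nonempty $A$. Let $p\ge1$.
At most $|\LL|^{p-1}2^{(p-1)r+\gamma n}\le|A|/2$ points of $A$ lie, for some map
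in $\LL^{p-1}$, in a fiber of $A$ of size at most $2^{\gamma n}$. Apply the
induction hypothesis to the other points. We obtain a map in $\LL^{p-1}$ for
which $A$ has at least $|\LL|^{1-p}2^{(1-\gamma)(p-1)r}$ fibers of size greater
than $2^{\gamma n}$. Apply \eqref{short} to each of them, and append the member
of $\LL$ that occurs most often. This proves the claim.

Let $p'$ be the largest integer with $2^{p'r+\gamma n}\le|H|$. Let $p$ be the
largest integer with $2^{pr+\gamma n}\le|A|$ and $(p+p')r\le n$. In both
definitions negative values are replaced by $0$. Then
$2^{(p+p')r}\ge2^{-4\gamma n}\min(2^n,|A||H|)$. The claim provides
$\Lambda\in\LL^p$ and $\Lambda'\in\LL^{p'}$ with
$|\Lambda A|\ge2^{pr-2\gamma n}$ and $|\Lambda'H|\ge2^{p'r-2\gamma n}$. Let $S$
be $\Lambda$ followed by a fixed linear injection of $\F_2^{pr}$ into
$\ker\Lambda'$. Then $|SA+H|\ge|\Lambda A|\,|\Lambda'H|$, which is the required
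bound. The number of possible pairs $(\Lambda,\Lambda')$ does not depend on $n$.
\end{proof}

\begin{lemma}[Kakeya bound, after \cite{DKSS}]\label{L:kakeya}
  Let $K,S\subset\F_Q^{\,s}$, where $Q^s=2^n$, and let $\eta\in(0,1)$ and
  $g\ge1$. Suppose that every point of $S$ lies on a polynomial curve
  $\F_Q\to\F_Q^{\,s}$ of degree at most $g$ which sends at least $\eta Q$
  parameters into $K$. Then
  $|K|\ge(\eta/2g)^s\,|S|/(n+1)$.
\end{lemma}

\begin{proof}
We may assume that $S$ is nonempty. A random choice shows that at most
$(n+1)2^n/|S|$ translates of $S$ cover the space. Let $K'$ be the union of the
same translates of $K$. It suffices to show that $|K'|\ge(\eta Q/2g)^s$.

Let $M$ be even and let $d$ be the largest integer below $\eta QM/2g$. If
$|K'|\binom{M+s-1}{s}<\binom{d+s}{s}$, then a nonzero polynomial $P$ of degree
at most $d$ vanishes to order $M$ on $K'$. A Hasse derivative of $P$ of order
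less than $M/2$, restricted to a translated curve, has degree at most $gd$ and
at least $\eta QM/2$ zeros with multiplicity. So this restriction is zero, and
$P$ vanishes to order $M/2$ at every point. The Schwartz--Zippel lemma with
multiplicities \cite{DKSS} says that this forces $d\ge QM/2$, which is false.
Hence $|K'|\ge\binom{d+s}{s}/\binom{M+s-1}{s}$. Let $M\to\infty$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:mix}]
It suffices to construct a $(10\gamma,2\eta)$-mixing list for small
$\gamma,\eta$. Take $S_1,\dots,S_h$ from Lemma~\ref{L:somewhere}. Let
$Q\ge2h$ be a fixed power of $2$, so large that
$(\eta/(2h+2))^{1/\log_2Q}\ge2^{-\gamma/2}$. Identify $\F_2^n$ with the field
$\F_{2^n}\supset\F_Q$. Choose distinct nodes $z_1,\dots,z_h\in\F_Q$, let $\ell_i$
be their Lagrange polynomials, and set
$$
R(z)a=\sum_{i}\ell_i(z)\,S_ia+(\omega+z\omega')\,a\prod_i(z-z_i),\qquad z\in\F_Q .
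$$
The elements $\omega,\omega'\in\F_{2^n}$ will be chosen below.

Fix $A$ and $H$. Each point $S_ia+y$ of $S_iA+H$ lies on the curve
$z\mapsto R(z)a+y$, which has degree at most $h+1$. Suppose that
$|R(z)A+H|\le\lambda$ for at least $\eta Q$ values of $z$. Apply
Lemma~\ref{L:kakeya} to the union $K$ of these sets. It gives
$Q\lambda\ge2^{-\gamma n/2}|S_iA+H|/(n+1)$ for every $i$. So for all but
$\eta Q$ values of $z$,
$$
|R(z)A+H|\ge2^{-9\gamma n}\min(2^n,|A||H|).
$$

We keep only those $z$ that are not nodes. Let $\omega,\omega'$ be uniformly
random. For $a\ne0$ and $z\ne z'$, the pair $(R(z)a,R(z')a)$ is uniform.
So each of the spaces $\ker R(z)$ and $R(z)^{-1}H_0\cap R(z')^{-1}H_0$ has less
than one nonzero element on average. Fix $\omega,\omega'$ for which all of them
have size at most $Q^2$. Make each $R(z)$ invertible by adding a map of rank at
most $2\log_2Q$. This changes the sizes of all the sets considered by bounded
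factors.
\end{proof}

We shall use mixing lists in the following form, which is a guarantee for each
individual point.

\begin{lemma}[Even loads]\label{L:load}
  Let $\RR$ be a $(\gamma,\eta)$-mixing list of bounded length, let
  $B\subset\F_2^n$, and let $H$ be a subspace. There are sets $B_R\subset B$,
  $R\in\RR$, with two properties. Each point of $B$ belongs to all but an $\eta$
  fraction of them. Each coset of $H$ contains at most
  $O(n)\,2^{\gamma n}\max(1,|B||H|/2^n)$ points of $RB_R$.
\end{lemma}

\begin{proof}
Let $D=|\RR|$ and $f=2^{D+2}2^{\gamma n}\max(1,|B||H|/2^n)$. Given a nonempty
$B'\subset B$, call $a\in B'$ crowded for $R$ if $Ra+H$ contains more than $f$
points of $RB'$. Suppose that more than half of the points of $B'$ are crowded
for more than $\eta D$ maps. Then some $A\subset B'$ with
$|A|\ge2^{-D-1}|B'|$ consists of points crowded for one and the same collection
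of more than $\eta D$ maps. For each of these maps, $RA$ meets fewer than
$|B'|/f\le2^{-\gamma n}\min(|A|,2^n/|H|)$ cosets. This contradicts mixing.

So at least half of the points of $B'$ are crowded for at most $\eta D$ maps.
Remove them, and put each into those $B_R$ for which it is not crowded. Starting
from $B'=B$, this exhausts $B$ in $n+1$ rounds. Each round adds at most $f$
points to a coset.
\end{proof}

\subsection{Spread bases}

Define operators on $\CC^{\F_2^n}$ by $X_he_a=e_{a+h}$ and
$Z_\zeta e_a=(-1)^{\zeta\cdot a}e_a$. A unitary matrix $U$ is {\em Clifford} if
each $U^*X_hZ_\zeta U$ is a scalar multiple of some $X_{h'}Z_{\zeta'}$. The map
$\overline U(h,\zeta)=(h',\zeta')$ is then linear and invertible. Clifford
matrices form a group. It contains $\Id\otimes V$ for Clifford $V$, and the
permutations $P_Re_a=e_{Ra}$ for invertible linear $R$. It is standard that every
linear map preserving the form $h\cdot\zeta'+h'\cdot\zeta$ is $\overline U$ for
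a Clifford matrix $U$ with entries in $\mathbb{Q}(i,\sqrt2)$, which can be
computed in time $2^{Cn}$; see \cite{AG}.

Let $\mu_U(\zeta)$ be the first component of $\overline U(0,\zeta)$, and let
$\chi(U)=|\ker\mu_U|$. The next lemma shows that a Clifford matrix with bounded
$\chi$ behaves like the Fourier transform.

\begin{lemma}[Clifford identities]\label{L:cliff}
  For a Clifford matrix $U$, a vector $x$ and $w=|Ux|^2$, we have
  \begin{equation}\label{cliff}
    |\widehat w(\zeta)|\le(|x|*|x|)(\mu_U\zeta),\qquad
    \|Ux\|_4^4\le2^{-n}\chi(U)\,\big\||x|*|x|\big\|_2^2 .
  \end{equation}
  The largest modulus of an entry of $U$ is $(\chi(U)/2^n)^{1/2}$. In
  particular, $\chi(U^*)=\chi(U)$.
\end{lemma}

\begin{proof}
The first bound follows from $\widehat w(\zeta)=\langle x,U^*Z_\zeta Ux\rangle$,
and the second from Parseval's identity. If $x=e_a$, then $|\widehat w|$ is the
indicator of $\ker\mu_U$. So $\max w\le2^{-n}\chi(U)=\sum w^2\le\max w$.
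\end{proof}

\begin{lemma}[General position]\label{L:generic}
  For any Clifford matrices $A_i,B_i$, $i\le p$, there is a Clifford matrix $M$
  with $\chi(A_iMB_i)\le2p$ for all $i$.
\end{lemma}

\begin{proof}
We have $\chi(A_iMB_i)=|\overline M(Y_i)\cap Y_i'|$ for two subspaces $Y_i,Y_i'$
of size $2^n$ that do not depend on $M$. Use dual bases to identify $h$ and
$\zeta$ with elements of $\F_{2^n}$, so that $h\cdot\zeta=\Tr(h\zeta)$. The group
$SL_2(\F_{2^n})$ preserves the above form and is transitive on nonzero vectors.
For $\overline M$ uniform in this group, each intersection has expected size
$1+(2^n-1)^2/(4^n-1)<2$.
\end{proof}

The first property below is an uncertainty principle of the kind proved by Indyk
\cite{Ind} and by Fawzi, Hayden and Sen \cite{FHS}. We use their recursion, which
alternates unbiased bases with extractors. Our linear mixing lists allow us to
keep the number of bases bounded and to obtain the second property.

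\begin{proposition}[Spread bases]\label{P:bases}
  Let $t\ge0$ be an integer and let $\gamma,\eta\in(0,1)$. There is $L$ such that
  for admissible $n$ one can find Clifford matrices $U_1,\dots,U_L$ on $n$ bits
  with the following properties.
  \begin{enumerate}
    \item {\em (Spreading)} For all sets $T_l$ of size at most
      $2^{(1-2^{-t}-\gamma)n}$ and all vectors $y$, we have
      $\sum_l\|(U_ly)|_{T_l}\|_2^2\le\eta L\|y\|_2^2$.
    \item {\em (Transitions)} If $l\ne l'$, then $U_lU_{l'}^*=\Id\otimes V$.
      Here $V$ is a Clifford matrix on the last $r$ bits,
      $r\in\{n,n/2,\dots,n/2^{t-1}\}$, and $\chi(V)=O(1)$.
  \end{enumerate}
\end{proposition}

\begin{proof}
For $t=0$ the sets are empty, and we take $L=1$. Let $t\ge1$. Take a list
$\mathcal V$ of matrices on $n/2$ bits for the parameters $(t-1,\gamma,\eta/4)$.
Multiplying all of them on the right by one Clifford matrix preserves both
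properties. So by Lemma~\ref{L:generic} we may assume that $\chi(V)=O(1)$ for
$V\in\mathcal V$. Let $\RR$ be a $(\gamma/4,\eta/4)$-mixing list from
Proposition~\ref{P:mix}, and put $W_{V,R}=(\Id\otimes V)P_R$.

Let $p=\lceil8/\eta\rceil$. By Lemma~\ref{L:generic}, choose $M_1,\dots,M_p$ one
after another so that $\chi(WM_iM_{i'}^*W'^*)=O(1)$ for $i\ne i'$. Here $W,W'$
range over the matrices $W_{V,R}$ and the identity. Our list consists of all
products $W_{V,R}M_i$.

\smallskip
{\sc Part 2.} Pairs with different $i$ are covered by the choice of the $M_i$.
Pairs with the same $i$ and the same $R$ are covered by induction. It remains to
consider $W_{V,R}W_{V',R'}^*$ for different members $R,R'$. A row of $W_{V,R}$ is
supported on a coset of $R^{-1}H_0$, and its entries are $O(2^{-n/4})$. This coset
meets a coset of $R'^{-1}H_0$ in $O(1)$ points. So the product has entries
$O(2^{-n/2})$, and Lemma~\ref{L:cliff} gives $\chi=O(1)$.

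\smallskip
{\sc Part 1.} Let $\|y\|_2=1$. The entries of $M_iM_{i'}^*$, $i\ne i'$, are at
most $K2^{-n/2}$ in modulus, where $K=O(1)$. Put $s=2^{n/2}/Kp$ and
$S_i=\{a:|(M_iy)(a)|^2>1/s\}$, so that $|S_i|<s$. Take the rows of $M_i$ indexed
by $S_i$, for all $i$ together. By Gershgorin's theorem their Gram matrix has norm
at most $2$. Hence $\|(M_iy)|_{S_i}\|_2^2\le\eta/4$ on average over $i$.

Call $a_1\in\F_2^{n/2}$ heavy for $(R,i)$ if, for some $V$, the set $T_{V,R,i}$
has more than $2^{(1-2^{1-t}-\gamma)n/2}$ points with first half $a_1$. There are
at most $|\mathcal V|\,2^{(1-\gamma)n/2}$ heavy values. For every other $a_1$,
apply the induction hypothesis to the vector $(P_RM_iy)(a_1,\cdot)$. These values
together contribute at most $\eta/4$ to the average of $\|(U_ly)|_{T_l}\|_2^2$.

The heavy values contribute at most the squared norm of $M_iy$ on the set of $a$
for which the first half of $Ra$ is heavy. Let $A_i$ be the set of $a$ for which
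this happens for more than an $\eta/4$ fraction of the maps $R$. Some
$A\subset A_i$ with $|A|\ge2^{-|\RR|}|A_i|$ has the same collection of such maps
at all its points. Mixing, applied to $A$ and $H_0$, gives
$$
2^{-\gamma n/4}\min(|A|,2^{n/2})\le|\mathcal V|\,2^{(1-\gamma)n/2}.
$$
Therefore $|A_i|=O(2^{n/2-\gamma n/4})\le\eta s/4$. So each of the sets $S_i$,
$A_i\setminus S_i$ and $\F_2^n\setminus A_i$ contributes at most $\eta/4$ on
average.
\end{proof}

\section{Proof of Theorem~\ref{T:main}}\label{s: proof}

The main theorem follows from a statement about the individual matrices
$\Phi_\sigma$. It says that each column of a sparse set is in good position for
almost all seeds, and that no seed is very bad.

\begin{theorem}[Isometry for most seeds]\label{T:seed}
  For $\e\in(0,1/8)$ and $\eta\in(0,1)$ there is $L$ with the following property.
  For every $\beta\in(0,1)$ and $q=2^\nu$ with $\nu$ admissible, there is a list of
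  $q^4\times Lq^4$ matrices $\Phi_\sigma$ with unit columns, whose length does
  not depend on $q$, such that every set $S$ of at most $q^{3-4\e}$ column labels
  satisfies:
  \begin{enumerate}
    \item $\|\Phi_\sigma x\|_2^2\le\eta L\|x\|_2^2$ for all $\sigma$ and all $x$
      supported on $S$.
    \item There are sets $S_\sigma\subset S$ such that each element of $S$
      belongs to all but a $\beta$ fraction of them, and
      $$
      \big|\,\|\Phi_\sigma x\|_2^2-\|x\|_2^2\,\big|\le\frac{L}{\nu}\|x\|_2^2
      \qquad\text{for all $x$ supported on $S_\sigma$}.
      $$
  \end{enumerate}
\end{theorem}

It is essential that $L$ does not depend on $\beta$. This lets us use many more
seeds than bases. To keep the number of columns large, we send different linear
combinations of the signal to different seeds, much as in the codes of Alon,
Edmonds and Luby \cite{AEL}.

\begin{proof}[Proof of Theorem~\ref{T:main} from Theorem~\ref{T:seed}]
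We may assume that $\e<1/8$. Take $\eta=c_1\delta^2/\kappa$ with a small constant
$c_1$, and let $L$ be given by Theorem~\ref{T:seed}. Part~1 applied to one column
shows that $\eta L\ge1$. Hence $\rho:=4\kappa/L\le4c_1\delta^2$. Choose $\beta$
with $\beta\log(e/\beta)\le\rho$. By repeating the list, we may assume that its
length $D$ is divisible by $L$. Put $d=\rho D$.

There are at most $e^d$ sets of $\lfloor\beta D\rfloor$ seeds. So Part~4 of
Theorem~\ref{T:known} and the union bound give a $D\times d$ matrix with entries
$\pm D^{-1/2}$ whose rows $\theta_\sigma$ satisfy
\begin{equation}\label{theta}
  \Big|\sum_\sigma\langle\theta_\sigma,y\rangle^2-1\Big|\le C\sqrt\rho,\qquad
  \sum_{\sigma\in I}\langle\theta_\sigma,y\rangle^2\le C\rho
\end{equation}
for all unit vectors $y\in\R^d$ and all sets $I$ with $|I|\le\beta D$.

Let $\Psi$ be the stack of the matrices $\Phi_\sigma\otimes\theta_\sigma$. Its
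columns have unit norm. View a real unit signal $X$ as an $Lq^4\times d$ array.
Then $\Psi X=(\Phi_\sigma x_\sigma)_\sigma$, where
$x_\sigma=X\theta_\sigma^{T}$. Suppose that $X$ is $q^{3-4\e}$-sparse, and let
$S$ be the set of its nonzero rows. Write $x_\sigma=g_\sigma+b_\sigma$, where
$g_\sigma$ is the restriction of $x_\sigma$ to $S_\sigma$. Applying \eqref{theta}
to each row of $X$, we get
$$
\sum_\sigma\|b_\sigma\|_2^2\le C\rho,\qquad
\Big|\sum_\sigma\|g_\sigma\|_2^2-1\Big|\le2C\sqrt\rho .
$$
Part~1 of Theorem~\ref{T:seed} gives
$\sum_\sigma\|\Phi_\sigma b_\sigma\|_2^2\le C\rho\eta L=4Cc_1\delta^2$.
Part~2 applies to the vectors $g_\sigma$. By the triangle inequality,
$|\,\|\Psi X\|_2-1|\le\delta/3$ if $c_1$ is small and $\nu$ is large.

Separate the real and imaginary parts of $\Psi$. We obtain a real matrix with
$m'=2Dq^4$ rows and $2\kappa m'$ unit columns, and with $\delta_k\le\delta$ for
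$k\le q^{3-4\e}$. Given a large $m$, take the largest available $m'\le m$. The
ratio $m/m'$ is bounded. Form the direct sum of $\lfloor m/m'\rfloor$ copies of
our matrix, add zero rows, and keep $\kappa m$ columns. This does not increase
$\delta_k$. Finally, $q^{3-4\e}\ge m^{3/4-2\e}$ for large $m$, and $\e$ is
arbitrary. The running time is checked in Section~\ref{s: implementation}.
\end{proof}

We turn to Theorem~\ref{T:seed}. Put $n=3\nu$, and identify $\F_q^3$ with
$\F_2^n$ as an additive group. Write its points as $(u,v)$ with $u\in\F_q$ and
$v\in\F_q^2$. Its characters are $\psi(\xi u+\tau\cdot v)$, where
$\psi=(-1)^{\Tr}$. Let $\Gamma$ be the subspace of the $q$ characters with
$\tau=0$.

\begin{definition}[Thin and invisible sets]
  Let $\WW$ be the convex set of probability vectors $w$ on $\F_q^3$ such that
  $\sum_{\zeta\in\zeta_0+\Gamma}|\widehat w(\zeta)|\le q^\e$ for every $\zeta_0$.
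  A set $B\subset\F_q^3$ is {\em invisible} if $w(B)\le q^{-\e}$ for all
  $w\in\WW$. It is {\em thin} if $E(A)\le q^{3-\e}|A|$ for all $A\subset B$.
\end{definition}

Both properties pass to subsets. Lemma~\ref{L:overlap} will show that either of
them is enough to make columns from two bases nearly orthogonal.
Lemma~\ref{L:shears} will show that one of them can be arranged, for each point,
under all shears but one. First we record what a shear does to a measure in $\WW$.

\begin{lemma}[Flattening the spectrum]\label{L:flat}
  If $w\in\WW$, $j\ne0$ and $\zeta\notin\Gamma$, then
  $|\widehat{w\circ\pi_j}(\zeta)|\le4q^{\e-1/2}$.
\end{lemma}

\begin{proof}
Write $\zeta=(\xi,\tau)$ with $\tau\ne0$. By Fourier inversion,
$$
\widehat{w\circ\pi_j}(\xi,\tau)=\sum_{\xi'}\widehat w(\xi',\tau)\cdot
\frac1q\sum_u\psi\big((\xi+\xi')u+j\tau_1u^3+j\tau_2u^5\big).
$$
The polynomial has degree $3$ or $5$. Apply Part~3 of Theorem~\ref{T:known}.
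\end{proof}

The next lemma is the heart of the proof. It is in the spirit of the low-energy
decomposition of Balog and Wooley \cite{BW}. The passage from Fourier decay to a
fourth moment is the one familiar from restriction theory, see \cite{MT}.

\begin{lemma}[At most one bad shear]\label{L:shears}
  Let $J\subset\F_q$ have bounded size, and let $q$ be large. Suppose that
  $B\subset\F_q^3$ has at most $f=q^{1-3\e}$ points with any given first
  coordinate. Then there are sets $B_j\subset B$, $j\in J$, with two properties.
  Each point of $B$ is missing from at most one of them. Each set $\pi_jB_j$ is a
  union of at most $2(n+1)$ sets, each of which is thin or invisible.
\end{lemma}

\begin{proof}
We describe one round, which disposes of at least half of the points of a
nonempty $B$. The hypothesis passes to subsets, so $n+1$ rounds will suffice.

\smallskip
{\sc Step 1: The visible part.}
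Fix $j$. As long as possible, remove from $\pi_jB$ a nonempty set $A$ for which
some $w_A\in\WW$ is at least $q^{-\e}/((n+1)|A|)$ at every point of $A$. What
remains is invisible. Indeed, the $i$-th largest value on it of any $w\in\WW$ is
less than $q^{-\e}/((n+1)i)$, and $\sum_{i\le2^n}1/i\le n+1$. Let $Q_j\subset B$
be the preimage of the removed points. If it is nonempty, then
$w_j=|Q_j|^{-1}\sum_A|A|\,w_A$ belongs to $\WW$, and
\begin{equation}\label{major}
  w_j(\pi_ja)\ge\frac{q^{-\e}}{(n+1)|B|}\qquad\text{for }a\in Q_j .
\end{equation}

\smallskip
{\sc Step 2: Regularizing the energy.}
Start again from $\pi_jB$. Repeatedly remove a nonempty subset $A$ of the
remaining points that maximizes the ratio $E(A)/|A|$, as long as this ratio
exceeds $q^{3-\e}$. What remains is thin. Let $P_j\subset B$ be the preimage of
the removed points.

Deleting a point $a$ from $A$ destroys at most $4(1_A*1_A*1_A)(a)$ quadruples.
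By maximality, this number is at least $E(A)/|A|$. Group the removed sets
according to the interval $[\lambda,2\lambda)$ that contains their ratio, where
$\lambda$ is a power of $2$. The ratios are at most $q^4$, so there are at most
$2n$ groups. The union $F$ of a group was still present when its first member
was removed. Therefore
\begin{equation}\label{class}
  E(F)\le2\lambda|F|,\qquad 1_F*1_F*1_F\ge\lambda/4\ \text{ on }F,\qquad
  \lambda>q^{3-\e}/2 .
\end{equation}

\smallskip
{\sc Step 3: Comparing two shears.}
Let $j\ne j'$, let $Q_j$ be nonempty, and let $F$ be the union of a group for
$j'$. Put $Z=F\cap\pi_{j'}Q_j$ and $w'=w_j\circ\pi_{j+j'}$. Since
$\pi_{j+j'}\pi_{j'}=\pi_j$, the bounds \eqref{major} and \eqref{class} give
\begin{equation}\label{count}
  \frac{|Z|}{|B|}\cdot\frac{q^{-\e}\lambda}{4(n+1)}
  \le\sum_aw'(a)\,(1_F*1_F*1_F)(a)
  =q^{-3}\sum_\zeta\widehat{w'}(\zeta)\,\widehat{1_F}(\zeta)^3 .
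\end{equation}
Shears preserve the first coordinate. So $F$ has at most $f$ points with any
given $u$, and $|F|\le qf$. Parseval's identity on $\F_q$ gives
$\sum_{\zeta\in\Gamma}\widehat{1_F}(\zeta)^2\le q^2f^2$. Hence the characters in
$\Gamma$ contribute at most $q^{-3}|F|\,q^2f^2\le f^3$ to \eqref{count}. By
Lemma~\ref{L:flat} and the Cauchy--Schwarz inequality, the other characters
contribute at most
$$
4q^{\e-1/2}\cdot q^{-3}\sum_\zeta|\widehat{1_F}(\zeta)|^3
\le4q^{\e-1/2}\sqrt{|F|\,E(F)}\le6q^{\e+1/2}f\sqrt\lambda .
$$
Substituting the value of $f$ and the lower bound on $\lambda$, we obtain
$$
\frac{|Z|}{|B|}\le4(n+1)q^\e\big(2q^{-8\e}+9q^{-3\e/2}\big)\le44(n+1)q^{-\e/2}.
$$

\smallskip
{\sc Step 4: Removing half of the points.}
Sum the last estimate over the groups and over the pairs $j\ne j'$. For large
$q$, at least half of the points of $B$ belong to none of the sets
$Q_j\cap P_{j'}$ with $j\ne j'$. Such a point lies in $Q_j\cap P_j$ for at most
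one $j$. Put it into $B_j$ for all other $j$, and remove it from $B$. The points
added to $\pi_jB_j$ in this round lie in the union of the invisible set
$\pi_j(B\setminus Q_j)$ and the thin set $\pi_j(B\setminus P_j)$.
\end{proof}

We now use regularization to pass from these properties of sets to a bound for
arbitrary vectors.

\begin{lemma}[Overlap of two bases]\label{L:overlap}
  Let $U$ be a Clifford matrix on $n$ bits with $\chi(U)=O(1)$, and let $R,R'$ be
  invertible linear maps. Let each of $B,B'\subset\F_q^3$ be a union of at most
  $2(n+1)$ sets that are thin or invisible. Suppose that
  \begin{itemize}
    \item each coset of $\mu_UR^{-T}\Gamma$ has at most $q^\e/\chi(U)$ points of $R'B'$;
    \item each coset of $\mu_{U^*}R'^{-T}\Gamma$ has at most $q^\e/\chi(U)$ points of $RB$.
  \end{itemize}
  Then, for large $n$, the submatrix of $U$ with rows $RB$ and columns $R'B'$ has
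  norm at most $1/n$.
\end{lemma}

\begin{proof}
Otherwise there are unit vectors $x$ on $RB$ and $y$ on $R'B'$ with
$|\langle x,Uy\rangle|>1/n$. Discard their coordinates of modulus at most
$2^{-n}$. This changes the inner product by at most $2^{1-n/2}$. Sort the other
coordinates into $n$ dyadic classes, and split each class along the thin and
invisible sets. Each vector falls into at most $4n^2$ pieces. Choose the best
pair of pieces and normalize them. We get new unit vectors $x,y$, with supports
$RA$ and $R'A'$, such that
$$
|\langle x,Uy\rangle|\ge n^{-6},\qquad
\|x\|_\infty\le2|A|^{-1/2},\qquad \|y\|_\infty\le2|A'|^{-1/2},
$$
and each of $A,A'$ is thin or invisible. The hypotheses are symmetric under
$U\mapsto U^*$, so we may assume that $|A'|\le|A|$.

The set $A$ is not thin. Indeed, by the Cauchy--Schwarz inequality, the second
bound in \eqref{cliff}, and the identity $E(RA)=E(A)$,
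$$
n^{-24}\le\|(U^*x)|_{R'A'}\|_2^4\le|A|\,\|U^*x\|_4^4
\le\frac{16\chi(U)E(A)}{q^3|A|}.
$$
So $E(A)>q^{3-\e}|A|$.

The set $A$ is not invisible either. The probability vector
$w(a)=|(Uy)(Ra)|^2$ has $w(A)\ge n^{-12}>q^{-\e}$, and we claim that $w\in\WW$.
The first bound in \eqref{cliff} gives
$|\widehat w(\zeta)|\le(|y|*|y|)(\mu_UR^{-T}\zeta)$. Put $H=\mu_UR^{-T}\Gamma$.
As $\zeta$ runs over $\zeta_0+\Gamma$, the point $\mu_UR^{-T}\zeta$ covers some
coset $h_0+H$ at most $\chi(U)$ times. Therefore
$$
\sum_{\zeta\in\zeta_0+\Gamma}|\widehat w(\zeta)|
\le\chi(U)\sum_{\substack{a,a'\in R'B'\\ a+a'\in h_0+H}}
\frac{|y(a)|^2+|y(a')|^2}{2}\le q^\e,
$$
since each $a$ has at most $q^\e/\chi(U)$ partners $a'$. We have reached a
contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:seed}]
Choose $t$ with $2^{-t}\le\e/3$, and put $\gamma=2^{-t-1}\le\e/6$. Take
$U_1,\dots,U_L$ from Proposition~\ref{P:bases} with the parameters
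$(t,\gamma,\eta)$. Given $\beta$, let $\RR_0$ and $\RR$ be
$(\gamma,\beta/2L)$-mixing lists on $4\nu$ and $3\nu$ bits. Let $J\subset\F_q$
have $\lceil2/\beta\rceil$ elements. Define the matrices $\Phi_\sigma$ as in the
introduction. Columns in different blocks $b$ are orthogonal, and so are
different columns with the same $l$.

\smallskip
{\sc Part 1.} Fix a seed and a block, and let $T_l$ be the set of positions that
$S$ occupies there in basis $l$. Then
$|T_l|\le q^{3-4\e}\le2^{(1-2^{-t}-\gamma)n}$. The adjoint of this set of columns
is the map $y\mapsto((U_ly)|_{T_l})_l$. By Part~1 of Proposition~\ref{P:bases},
its squared norm is at most $\eta L$.

\smallskip
{\sc Part 2.} Regard $\sigma$ as uniformly random, so that its components are
independent. We obtain $S_\sigma$ from $S$ by three rounds of deletions.

First, for each $l$, apply Lemma~\ref{L:load} to the list $\RR_0$, the set
$\{z:(l,z)\in S\}$, and the subspace $\{0\}^2\times\F_q^2$. This deletes a given
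label with probability at most $\beta/2L$. Let $B^{b,l}\subset\F_q^3$ be the set
of surviving points in block $b$ and basis $l$. It depends only on $R_0$. The
number of its points with a given first coordinate is at most
$O(n)q^{4\gamma}q^{1-4\e}\le q^{1-3\e}$.

Second, apply Lemma~\ref{L:shears} to $B^{b,l}$, and keep only $B^{b,l}_{j_l}$.
This deletes a given label with probability at most $1/|J|\le\beta/2$.

Third, let $l'\ne l$, and let $r$ be the number of bits on which
$U_{l'}U_l^*$ acts according to Part~2 of Proposition~\ref{P:bases}. Put
$$
H_{l,l'}=
\begin{cases}
  \mu_{U_{l'}U_l^*}R_{l'}^{-T}\Gamma & \text{if } r=n,\\
  \{0\}\times\F_2^r & \text{if } r\le n/2.
\end{cases}
$$
Neither this subspace nor the set $\pi_{j_l}B^{b,l}_{j_l}$ depends on $R_l$.
Apply Lemma~\ref{L:load} to them with the list $\RR$, and keep the subset that
corresponds to $R_l$. Do this for every $l'\ne l$, and intersect the results.
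A given label is deleted with probability at most $(L-1)\beta/2L$.

Altogether a label is deleted with probability at most $\beta$. Now fix $\sigma$
and a block, and let $T_l$ be the set of surviving positions in basis $l$. The
Gram matrix between bases $l$ and $l'$ is the $T_l\times T_{l'}$ submatrix of
$U_lU_{l'}^*$. We claim that its norm is at most $1/n$. Note that
$|B^{b,l}|\le q^2$.

Suppose that $r=n$. Then $|H_{l,l'}|\le q$. So each coset of $H_{l,l'}$ contains
at most $O(n)2^{\gamma n}\le O(n)q^{\e/2}$ points of $T_l$, and the same holds
with $l$ and $l'$ exchanged. The claim follows from Lemma~\ref{L:overlap} with
$U=U_lU_{l'}^*$, $R=R_l$ and $R'=R_{l'}$.

Suppose that $r\le n/2$. Then $U_lU_{l'}^*$ is block diagonal over the cosets of
$H_{l,l'}$, and its entries are $O(2^{-r/2})$. Each coset contains at most
$O(n)2^{\gamma n}\max(1,2^r/q)$ points of $T_l$, and likewise of $T_{l'}$. So the
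norm is at most
$$
O(n)\,2^{\gamma n}\max\big(2^{-r/2},\,2^{r/2}/q\big)\le O(n)\,2^{-\gamma n}\le1/n .
$$
Here we used $r/2\ge2\gamma n$ and $2^{r/2}/q\le2^{-n/12}\le2^{-2\gamma n}$.

This proves the claim. Hence the Gram matrix of the columns in $S_\sigma$ differs
from the identity by at most $L/n$ in norm.
\end{proof}

\section{Implementation and limits of the construction}\label{s: implementation}

\subsection{Running time}

The sets $S_\sigma$ and the decompositions of Section~\ref{s: proof} occur only
in the analysis. The construction itself consists of linear algebra, the
dimension expanders of Theorem~\ref{T:known}, and three exhaustive searches.

The elements $\omega,\omega'$ in Proposition~\ref{P:mix} are found among at most
$q^8$ candidates. Each matrix in Lemma~\ref{L:generic} is found among at most
$q^9$ candidates. In both cases a candidate is tested by computing a bounded
number of ranks over $\F_2$. The sign matrix in \eqref{theta} has bounded size,
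and is tested by computing eigenvalues. The first two searches are performed a
bounded number of times, and $m\ge q^4$. So the {\em total running time} is
$C(\e,\delta,\kappa)m^C$. The entries of $\sqrt D\,\Phi$ lie in
$\mathbb{Q}(\sqrt2)$ and are computed exactly. The constants are far too large
for practical use.

\subsection{Vanishing parameters}

The numbers $m_0(\e,\delta,\kappa)$ and $C(\e,\delta,\kappa)$ can be computed
from rational parameters and the finitely many absolute constants in the results
quoted above. Given a large $m$, take the largest $i\le m$ for which these two
numbers, for the parameters $(1/i,1/i,i)$, are computed within $m$ steps and do
not exceed $m$. Then $i\to\infty$ as $m\to\infty$. Theorem~\ref{T:main} with
these parameters gives a single polynomial time algorithm that achieves
\eqref{goal} with $\alpha=3/4$.

\subsection{The exponent}

A random set of $s$ points in a group of order $q^3$ has energy at least
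$s^4/q^3$, and by the Cauchy--Schwarz inequality so does every set of this size.
Thus no set of more than $q^2$ points is thin. Also, a block of dimension $q^3$
cannot be an isometry on more than $q^3$ of its columns. Our construction is
within a factor $q^{C\e}$ of both limits. An exponent above $3/4$ would therefore
seem to need a replacement for the fourth moment in Lemma~\ref{L:overlap}.
Whether explicit matrices reach $\alpha=1$ remains open.

\begin{thebibliography}{99}

\bibitem{AG} S. Aaronson, D. Gottesman,
{\em Improved simulation of stabilizer circuits}, Phys. Rev. A 70 (2004), 052328.

\bibitem{AEL} N. Alon, J. Edmonds, M. Luby,
{\em Linear time erasure codes with nearly optimal recovery}, FOCS 1995.

\bibitem{BW} A. Balog, T. Wooley,
{\em A low-energy decomposition theorem}, Q. J. Math. 68 (2017), 207--226.

\bibitem{BKSSW} B. Barak, G. Kindler, R. Shaltiel, B. Sudakov, A. Wigderson,
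{\em Simulating independence: new constructions of condensers, Ramsey graphs,
dispersers, and extractors}, J. ACM 57 (2010).

\bibitem{BDFKK} J. Bourgain, S. Dilworth, K. Ford, S. Konyagin, D. Kutzarova,
{\em Explicit constructions of RIP matrices and related problems},
Duke Math. J. 159 (2011), 145--185.

\bibitem{BY} J. Bourgain, A. Yehudayoff,
{\em Expansion in $SL_2(\R)$ and monotone expanders},
Geom. Funct. Anal. 23 (2013), 1--41.

\bibitem{Can} E. Cand\`es,
{\em The restricted isometry property and its implications for compressed sensing},
C. R. Math. Acad. Sci. Paris 346 (2008), 589--592.

\bibitem{CT} E. Cand\`es, T. Tao,
{\em Decoding by linear programming},
IEEE Trans. Inform. Theory 51 (2005), 4203--4215.

\bibitem{DeV} R. DeVore,
{\em Deterministic constructions of compressed sensing matrices},
J. Complexity 23 (2007), 918--925.

\bibitem{DKSS} Z. Dvir, S. Kopparty, S. Saraf, M. Sudan,
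{\em Extensions to the method of multiplicities, with applications to Kakeya sets
and mergers}, SIAM J. Comput. 42 (2013), 2305--2328.

\bibitem{DS} Z. Dvir, A. Shpilka,
{\em Towards dimension expanders over finite fields},
Combinatorica 31 (2011), 305--320.

\bibitem{DW} Z. Dvir, A. Wigderson,
{\em Kakeya sets, new mergers, and old extractors},
SIAM J. Comput. 40 (2011), 778--792.

\bibitem{FHS} O. Fawzi, P. Hayden, P. Sen,
{\em From low-distortion norm embeddings to explicit uncertainty relations and
efficient information locking}, J. ACM 60 (2013).

\bibitem{FKS} K. Ford, D. Kutzarova, G. Shakan,
{\em Explicit RIP matrices: an update}, Acta Math. Hungar. 168 (2022).

\bibitem{GGMT} W. T. Gowers, B. Green, F. Manners, T. Tao,
{\em On a conjecture of Marton}, Ann. of Math. 201 (2025), 515--549.

\bibitem{Ind} P. Indyk,
{\em Uncertainty principles, extractors, and explicit embeddings of $\ell_2$ into
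$\ell_1$}, STOC 2007.

\bibitem{KM} C. K\"ummerle, D. G. Mixon,
{\em Explicit restricted isometries with $k=m^{2/3-o(1)}$}, arXiv:2611.14475.

\bibitem{LZ} X. Li, Y. Zhong,
{\em Explicit directional affine extractors and improved hardness for linear
branching programs}, CCC 2024.

\bibitem{LN} R. Lidl, H. Niederreiter,
{\em Finite Fields}, 2nd ed., Cambridge University Press, 1997.

\bibitem{MT} G. Mockenhaupt, T. Tao,
{\em Restriction and Kakeya phenomena for finite fields},
Duke Math. J. 121 (2004), 35--74.

\bibitem{NV} D. Needell, R. Vershynin,
{\em Uniform uncertainty principle and signal recovery via regularized orthogonal
matching pursuit}, Found. Comput. Math. 9 (2009), 317--334.

\bibitem{Raz} R. Raz, {\em Extractors with weak random seeds}, STOC 2005.

\bibitem{Tao} T. Tao,
{\em Open question: deterministic UUP matrices}, What's New, July 2, 2007.

\bibitem{TV} T. Tao, V. Vu,
{\em Additive Combinatorics}, Cambridge University Press, 2006.

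\bibitem{Ver} R. Vershynin,
{\em Introduction to the non-asymptotic analysis of random matrices},
in: Compressed Sensing, Cambridge University Press, 2012, 210--268.

\end{thebibliography}

\end{document}
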